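\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\osc}{\operatorname{osc}}
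\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mean}[1]{\langle #1\rangle}

\begin{document}

\title{Subcritical gaps are open for almost every frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the discrete Schr\"odinger operator with potential $\la V(\theta+n\al)$, where $V$ is an arbitrary real analytic function of smallest period~$1$. The dry Ten Martini problem asks whether all the gaps allowed by gap labelling are open. We show that, for every $\la$ outside a countable set and almost every $\al$, no gap is collapsed at a subcritical energy. In particular all gaps are open if moreover $\la$ is small. No genericity assumption is made on~$V$. If $V$ has a single maximum point and a single minimum point, no coupling with $0<|\la|\osc V\le4$ is exceptional. The proof views the obstruction to the closing of a gap as a quasianalytic function of a complex frequency, and continues it to the imaginary axis, where the question reduces to one about Toeplitz matrices.
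\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

This article is concerned with the dry Ten Martini problem for general analytic potentials. In a gap of the spectrum of a quasi-periodic Schr\"odinger operator of frequency~$\al$, the integrated density of states equals $k\al$ modulo~$1$ for some integer~$k$. The problem is to decide whether every label~$k$ does occur. It was raised by Kac and Simon for the almost Mathieu operator, whose potential is a cosine.

For that operator, the spectrum is a Cantor set at every irrational frequency \cite{AJ09}, and all gaps are open at non-critical coupling \cite{AYZ}, after partial results in \cite{CEY}, \cite{Pu04}, \cite{AJ10}. On the Diophantine side the decisive argument is due to Puig \cite{Pu04}. A collapsed gap gives a double eigenvalue of the Aubry dual operator, and this is impossible because the dual of the cosine model is a difference operator of order two.

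For other potentials the dual operator has higher order, or infinite range, and it can have double eigenvalues. Two ways round this difficulty are known. The first is to perturb the potential: at small coupling and Diophantine frequency, all gaps are open for generic or typical analytic potentials \cite{Pu06}, \cite{AJ10}. The second is to assume that the dual dynamics has a two-dimensional centre. This is the ``type~I'' condition of Ge, Jitomirskaya and You \cite{GJY23}, \cite{GJY26a}. Under it, openness of the gaps is proved for trigonometric polynomials in \cite{GJY23} (subcritical case) and \cite{LXZ} (supercritical case). Results valid for all analytic potentials concern the weaker property of Cantor spectrum, in the regime of positive Lyapunov exponent \cite{GS}, \cite{HSY}, \cite{GJY26b}. In the subcritical regime some parameters have to be excluded: Argentieri and Avila have announced small analytic potentials whose spectrum contains intervals (see the introduction of \cite{GJY26b}).

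We treat the subcritical regime for \emph{every} analytic potential, by excluding a null set of frequencies and a countable set of couplings. For an explicit dense class of potentials, no non-zero coupling needs to be excluded. We say nothing about gaps at critical or supercritical energies.

The main idea comes from the work of Carminati, Marmi and Sauzin \cite{CMS} on the invariant curves of the standard family. They run a Newton scheme uniformly on a closed set of complex frequencies which touches the real axis along a Diophantine Cantor set. A uniqueness theorem \cite{MS} then shows that the values of the solution on a real set of positive measure determine it far from the real axis, where there are no small divisors. We apply this to the obstruction to the closing of a gap. If a gap is collapsed for a positive measure set of real frequencies, then the dual operator has a double eigenvalue for all large imaginary frequencies. There it is self-adjoint with compact resolvent, and we prove that such a degeneracy cannot persist.

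\subsubsection*{Plan of the article}

Section~\ref{secres} states the results and reduces them to three propositions. Section~\ref{secnewton} contains a Newton scheme for cocycles with complex frequency. It is used in Section~\ref{seccont} to pass from real to imaginary frequencies. Section~\ref{sectoep} establishes two properties of Toeplitz matrices, from which we deduce in Section~\ref{secstrong} that only countably many couplings are exceptional. Section~\ref{secexpl} deals with potentials for which there is no exception.

\section{Statement of the results}\label{secres}

\subsection{Gaps and coexistence}

Throughout, $V$ is a non-constant real analytic function on $\TT=\RR/\ZZ$ whose smallest period is~$1$. We write $V_j$ for its Fourier coefficients, $\|V\|=\max|V|$ and $\osc V=\max V-\min V$. For $\la,\theta\in\RR$ and irrational $\al\in[0,1]$, consider on $\ell^2(\ZZ)$ the operator
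\[
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+\la V(\theta+n\al)\psi_n ,
\]
whose transfer matrix is
\[
A_{\la,E}(\theta)=\begin{pmatrix}E-\la V(\theta)&-1\\1&0\end{pmatrix}.
\]
Let $\cN\colon\RR\to[0,1]$ be the integrated density of states; it is continuous and non-decreasing. For $k\in\ZZ\setminus\{0\}$, the set
\[
I_k=\{E\in\RR\mid \cN(E)\equiv k\al \bmod 1\}
\]
is either the closure of a gap of the spectrum, or a single point of the spectrum. We say that the gap of label~$k$ is \emph{open} in the first case and \emph{collapsed} in the second. An energy $E$ of the spectrum is \emph{subcritical} \cite{Av15} if the products $A_{\la,E}(\theta+(n-1)\al)\cdots A_{\la,E}(\theta)$ grow subexponentially, uniformly in some strip $|\IM\theta|<\eps$.

\begin{definition}
The \emph{coexistence set} $\cC$ consists of the pairs $(\al,\la)$, with $\al\in[0,1]$ irrational, for which there are $E\in\RR$, a sign, and a real analytic $B\colon\RR/2\ZZ\to SL(2,\RR)$ such that
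\begin{equation}\label{eqcoex}
A_{\la,E}(\theta)B(\theta)=\pm B(\theta+\al).
\end{equation}
\end{definition}

The link with collapsed gaps is given by three known facts. In all of them $\al$ is Diophantine and $E$ belongs to the spectrum.
\begin{itemize}
\item[(F1)] There is $\la_*(V)>0$ such that the cocycle $(\al,A_{\la,E})$ is almost reducible whenever $|\la|<\la_*(V)$ \cite{AJ10}. For any $\la$, it is almost reducible if $E$ is subcritical \cite{Av23}.
\item[(F2)] If the cocycle is almost reducible and $\cN(E)\in\al\ZZ+\ZZ$, there are a real analytic $B\colon\RR/2\ZZ\to SL(2,\RR)$ and $c\in\RR$ with $B(\theta+\al)^{-1}A_{\la,E}(\theta)B(\theta)=\pm\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$ \cite{El}, \cite{AJ10}.
\item[(F3)] If $c\ne0$ in (F2), then $E$ is an endpoint of an open gap \cite{MP}, \cite{Pu04}.
\end{itemize}
These facts are used only to derive Corollary~\ref{corgaps}.

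\subsection{Absence of coexistence}

\begin{theorem}\label{thmmain}
Let $V$ be real analytic with smallest period~$1$.
\begin{itemize}
\item[(a)] There is a countable set $\mathcal E(V)\subset\RR$ such that, for every $\la\notin\mathcal E(V)$, the set $\{\al\mid(\al,\la)\in\cC\}$ has zero Lebesgue measure.
\item[(b)] For almost every $\al$, the set $\{\la\mid(\al,\la)\in\cC\}$ is countable.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thmexpl}
The set $\mathcal E(V)$ can be chosen with the following properties.
\begin{itemize}
\item[(a)] If $V_j\neq0$ for all $j\ge1$, then $\mathcal E(V)=\{0\}$.
\item[(b)] If $V$ attains its maximum at a single point of $\TT$ and its minimum at a single point of $\TT$, then $\mathcal E(V)$ contains no $\la$ with $0<|\la|\osc V\le4$.
\end{itemize}
\end{theorem}

For $V(\theta)=2\cos2\pi\theta$, the range in~(b) is $0<|\la|\le1$.

\begin{corollary}\label{corgaps}
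Let $\la\notin\mathcal E(V)$. For almost every $\al$, no gap is collapsed at a subcritical energy. If moreover $|\la|<\la_*(V)$, then for almost every $\al$ the gaps of all labels $k\neq0$ are open.

The same conclusions hold for almost every $\al$ and all $\la$ outside a countable set depending on~$\al$.
\end{corollary}

\begin{proof}
Let $\al$ be Diophantine and $I_k=\{E\}$, with $E$ subcritical or $|\la|<\la_*(V)$. By (F1) and (F2) the cocycle is conjugate to a triangular matrix, and $c=0$ by (F3). Hence $(\al,\la)\in\cC$, and Theorem~\ref{thmmain} applies.
\end{proof}

\begin{rem}
If the smallest period of $V$ is $1/d$, the change $(\theta,\al)\mapsto(d\theta,d\al)$ gives the same results for the labels $k\in d\ZZ$. These are the only labels allowed in that case.
\end{rem}

\subsection{The dual operator at complex frequencies}

Let $\nu\in\{0,\frac12\}$. We identify $u\in\ell^2(\ZZ+\nu)$ with the function $\psi(\theta)=\sum u_me^{2\pi im\theta}$, and we write $q^m=e^{2\pi im\al}$. The equation
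\[
\psi(\theta+\al)+\psi(\theta-\al)+\la V(\theta)\psi(\theta)=E\psi(\theta)
\]
is the eigenvalue equation of
\[
L_\nu(\al,\la)=D+\la V,\qquad (Du)_m=D_mu_m,\quad D_m=q^m+q^{-m},
\]
where $V$ acts on $\psi$ by multiplication. If $\IM\al>0$, then $|D_m|\to\infty$, and $L_\nu(\al,\la)$ is a closed operator on the domain of~$D$, with compact resolvent. If $\al=i\tau$ with $\tau>0$ and $\la$ is real, then $D_m=2\cosh(2\pi\tau m)$ and the operator is self-adjoint and bounded below. We then denote its eigenvalues, repeated according to multiplicity, by $E_0\le E_1\le\cdots$.

\begin{definition}
A real number $\la$ is \emph{degenerate} if there are $\nu$ and $J$ such that, for all large $\tau$, the eigenvalues $E_0,\dots,E_J$ of $L_\nu(i\tau,\la)$ are not all distinct. We denote by $\cD$ the set of degenerate numbers.
\end{definition}

\begin{proposition}\label{propcont}
If $\la\notin\cD\cup(-\cD)$, then $\{\al\mid(\al,\la)\in\cC\}$ has zero measure. If $\RR\setminus\cD$ is dense, then $\{\la\mid(\al,\la)\in\cC\}$ is countable for almost every~$\al$.
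\end{proposition}

\begin{proposition}\label{propcount}
The set $\cD$ is countable.
\end{proposition}

\begin{proposition}\label{propexpl}
Let $\la\neq0$. Suppose either that $V_j\ne0$ for all $j\ge1$, or that $\la V$ has a single minimum point on $\TT$ and $|\la|\osc V\le4$. Then $\la\notin\cD$.
\end{proposition}

\begin{proof}[Propositions~\ref{propcont}--\ref{propexpl} imply Theorems~\ref{thmmain} and~\ref{thmexpl}]
Take $\mathcal E(V)=\cD\cup(-\cD)$, and note that $0\in\cD$.
\end{proof}

The three propositions are proved in Sections~\ref{seccont}, \ref{secstrong} and~\ref{secexpl} respectively.

\subsection{Comments}

\subsubsection*{Why the frequency must be complex}

A smooth function of a real Diophantine frequency can vanish on a set of positive measure without vanishing identically. Smoothness in the sense of Whitney would therefore be of no use here. The complex extension provides uniqueness. It also removes the need for a small coupling, because the dependence on $\la$ is global once $\IM\al>0$.

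\subsubsection*{Open questions}

We do not know whether $\cD=\{0\}$ for every~$V$. Our proof of Proposition~\ref{propcount} lets the coupling vary in an essential way. The method starts from a reducible cocycle, so it does not reach critical energies. With several frequencies, the dual operator no longer has compact resolvent at complex frequencies, and another argument would be needed.

\section{A Newton scheme with complex frequency}\label{secnewton}

For an integer $M\ge4$, let
\begin{gather*}
\mathrm{DC}_M=\{\al\in\RR\mid \dist(j\al,\ZZ)\ge M^{-1}j^{-2}\text{ for all }j\ge1\},\\
K_M=\{\al\in\CC\mid \IM\al\ge\dist(\RE\al,\mathrm{DC}_M)\}.
\end{gather*}
The sets $\mathrm{DC}_M$ are closed and their union has full measure. By \cite[\S2.2]{CMS},
\begin{equation}\label{eqsd}
|q^j-1|^{-1}\le\sqrt2\,Mj^2\qquad\text{for }\al\in K_M,\ j\in\ZZ\setminus\{0\}.
\end{equation}

For $s\ge0$, let $\cA_s$ be the Banach algebra of Fourier series $X=\sum_{j\in\ZZ}X_je^{2\pi ij\theta}$, with $2\times2$ complex matrix coefficients, such that
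\[
\|X\|_s=\sum|X_j|e^{2\pi s|j|}<\infty .
\]
We put $\mean X=X_0$ and $X^+=\sum q^jX_je^{2\pi ij\theta}$, the formal version of $X(\theta+\al)$. If $X,Y,X^+,Y^+\in\cA_0$, then $(XY)^+=X^+Y^+$. If $X$ and $X^+$ are both at distance less than $1$ from $I$, the Neumann series gives $(X^{-1})^+=(X^+)^{-1}$.

The shift is unbounded when $\IM\al>0$. As in \cite{CMS}, we avoid estimating it by keeping track of $X$ and $X^+$ together. The counterterm $\La$ below is a device of Moser \cite{Mo}.

\begin{lemma}\label{lemkam}
Given $M$ and $s>0$, there are $\eps,C>0$ with the following property. For $\al\in K_M$ and $\|P\|_s<\eps$, there are a constant matrix $\La=\La(\al,P)$ and $Y\in\cA_0$ such that
\begin{gather}
Y^+=(I+P-\La)Y,\qquad \|Y-I\|_0,\ \|Y^+-I\|_0\le\tfrac1{10},\label{eqY}\\
|\La-\mean P|\le C\|P\|_s^2.\label{eqLa}
\end{gather}
The map $\La$ is continuous, holomorphic in $P$, and jointly holomorphic when $\al$ lies in the interior of~$K_M$.

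Moreover, if $Z^+=(I+P)Z$ for some $Z$ with $\|Z-I\|_0,\|Z^+-I\|_0\le\frac1{10}$, then $\La=0$.
\end{lemma}

\begin{proof}
We begin with a remark. If $U$ and $W$ are at distance at most $\frac1{10}$ from~$I$ in some $\cA_{s'}$, then $\|U^{-1}\La W-\La\|_{s'}\le\frac29|\La|$ for every constant matrix~$\La$. Hence
\begin{equation}\label{eqinv}
\La\mapsto\mean{U^{-1}\La W}\ \text{ is invertible, with inverse of norm}\le\tfrac97 .
\end{equation}

Put $s_n=2^{-n}s$, $Y_0=I$ and $\La_0=0$. Suppose that $Y_n$ and $Y_n^+$ are at distance at most $\frac1{10}$ from $I$ in $\cA_{s_n}$, and let
\[
R_n=(Y_n^+)^{-1}(I+P-\La_n)Y_n-I,\qquad r_n=\|R_n\|_{s_n}.
\]
By \eqref{eqinv} there is a unique constant matrix $\La'$ such that
\[
S=R_n-(Y_n^+)^{-1}\La'Y_n
\]
has zero mean. It satisfies $|\La'|\le2r_n$ and $\|S\|_{s_n}\le3r_n$. Define $X$ by $X_0=0$ and $X_j=S_j/(q^j-1)$, so that $X^+=X+S$. By \eqref{eqsd},
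\[
\|X\|_{s_{n+1}},\ \|X^+\|_{s_{n+1}}\le C_04^nr_n ,
\]
where $C_0\ge1$ depends only on $M$ and~$s$. Set $Y_{n+1}=Y_n(I+X)$ and $\La_{n+1}=\La_n+\La'$. If $C_04^nr_n\le\frac12$, then
\[
R_{n+1}=(I+X^+)^{-1}(I+S)(I+X)-I=(I+X^+)^{-1}SX ,
\]
so $r_{n+1}\le6C_04^nr_n^2$. In other words, $\rho_n=6C_04^{n+1}r_n$ satisfies $\rho_{n+1}\le\rho_n^2$.

We have $\rho_0=24C_0\|P\|_s$. If $\eps$ is small, then $\sum\rho_n\le2\rho_0$ is small, so the inductive assumption on $Y_n$ and $Y_n^+$ persists. The sequences $Y_n$, $Y_n^+$ and $\La_n$ converge in $\cA_0$, uniformly in $(\al,P)$, and the limits satisfy~\eqref{eqY}. The first correction $\La'$ is $\mean P$, and the others add up to $O(\rho_0^2)$. This gives~\eqref{eqLa}.

The operator $S\mapsto X$, from $\cA_{s_n}$ to $\cA_{s_{n+1}}$, is the norm limit of its Fourier truncations, uniformly on~$K_M$. It is thus continuous in $\al$, and holomorphic in the interior of~$K_M$. By induction each $\La_n$ has the regularity claimed for $\La$, and this passes to the uniform limit.

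Finally, let $Z$ be as in the statement and put $X=Z^{-1}Y$. Then
\[
X^+-X=-(Z^+)^{-1}\La Y .
\]
The left-hand side has zero mean, so $\La=0$ by~\eqref{eqinv}.
\end{proof}

\section{From real to imaginary frequencies}\label{seccont}

This section contains the proof of Proposition~\ref{propcont}.

\subsection{Reduction to compact families}

Suppose that \eqref{eqcoex} holds. The matrix $B(\theta)^{-1}B(\theta+1)$ is invariant under the shift by~$\al$, hence constant. Its square is $I$ and its determinant is~$1$, so it equals $\pm I$. Thus $B(\theta+1)=e^{2\pi i\nu}B(\theta)$ with $\nu\in\{0,\frac12\}$.

Conjugation by $\operatorname{diag}(1,-1)$ maps $A_{\la,E}$ to $-A_{-\la,-E}$. At the cost of changing $\la$ into $-\la$, it is therefore enough to treat the sign $+$ in~\eqref{eqcoex}.

Let $\cY_{M,\nu}$ be the set of solutions $(\al,\la,E,B)$ of \eqref{eqcoex}, with the sign $+$ and with this value of~$\nu$, such that
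\begin{itemize}
\item $\al\in\mathrm{DC}_M\cap[0,1]$ and $|\la|,|E|\le M$;
\item $B$ extends holomorphically to $|\IM\theta|<1/M$, with $|B|\le M$ there.
\end{itemize}
We use the topology of locally uniform convergence for~$B$. By Montel's theorem $\cY_{M,\nu}$ is compact. Apart from a null set of frequencies, every solution with the sign $+$ lies in one of these countably many sets.

\subsection{A local equation for coexistence}

\begin{lemma}\label{lemlocal}
Let $y_0=(\al_0,\la_0,E_*,B_0)\in\cY_{M,\nu}$. There is $\delta>0$ such that, with
\[
\cK=\{\al\in K_M\mid |\RE\al-\al_0|\le\delta,\ \IM\al\le2\delta\},
\]
the following holds. There is a continuous matrix-valued function $G(\al,\la)$ on $\cK\times\{|\la-\la_0|<\delta\}$, holomorphic in $\la$, and in $\al$ inside $\cK$, such that:
\begin{itemize}
\item[(i)] $G(\al,\la)=0$ for every $(\al,\la,E,B)$ in a neighbourhood of $y_0$ in $\cY_{M,\nu}$;
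\item[(ii)] if $G(\al,\la)=0$ and $\IM\al>0$, then $L_\nu(\al,\la)$ has an eigenvalue of modulus at most $M+1$ with two independent eigenvectors.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $s>0$ such that $V$ and $B_0$ are holomorphic and bounded for $|\IM\theta|<3s$. The function
\[
P(\theta)=B_0(\theta+\al)^{-1}A_{\la,E}(\theta)B_0(\theta)-I
\]
is $1$-periodic. As an element of $\cA_s$, it depends holomorphically on $(\al,\la,E)$ near $(\al_0,\la_0,E_*)$, and it vanishes at that point. Write $\La(\al,\la,E)$ for the corresponding counterterm of Lemma~\ref{lemkam}.

Let $(\psi_1,\psi_2)$ be the first row of $B_0(\theta)$. By \eqref{eqcoex}, it is also the second row of $B_0(\theta+\al_0)$. Hence, at the base point,
\[
\partial_EP=\begin{pmatrix}\psi_2\\-\psi_1\end{pmatrix}\begin{pmatrix}\psi_1&\psi_2\end{pmatrix}.
\]
The mean of its upper right entry is $b=\int_0^1\psi_2^2$. This is positive, since otherwise the second column of $B_0$ would vanish. By~\eqref{eqLa},
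\[
\La_{12}(\al,\la,E)=b(E-E_*)+O\big(|\al-\al_0|+|\la-\la_0|+|E-E_*|^2\big).
\]
Fix a small $\rho\in(0,1)$, and then a much smaller~$\delta$. By Rouch\'e's theorem, $\La_{12}(\al,\la,\cdot)$ has exactly one zero $E(\al,\la)$ in the disc $|E-E_*|<\rho$, and none on its boundary. The residue formula shows that $E(\al,\la)$ has the same regularity as~$\La$. We set
\[
G(\al,\la)=\La\big(\al,\la,E(\al,\la)\big).
\]

(i) Let $(\al,\la,E,B)\in\cY_{M,\nu}$ be close to~$y_0$. Then $\al\in\cK$, and $Z=B_0^{-1}B$ is $1$-periodic, close to $I$ in $\cA_0$, and satisfies $Z^+=(I+P)Z$. Since $\al$ is real, $\|Z^+-I\|_0=\|Z-I\|_0$. Lemma~\ref{lemkam} gives $\La(\al,\la,E)=0$. Hence $E=E(\al,\la)$ and $G(\al,\la)=0$.

(ii) Take $E=E(\al,\la)$ and $W=B_0Y$, with $Y$ as in Lemma~\ref{lemkam}. Both $W$ and $W^+=B_0(\cdot+\al)Y^+$ are absolutely convergent Fourier series with indices in $\ZZ+\nu$, and $W^+=A_{\la,E}W$. Let $u$ be the sequence of coefficients of an entry of the first row of~$W$. The second row of the equation says that the entry below it has coefficients $q^{-m}u_m$. The first row then says that $Du\in\ell^1$ and $Du+\la Vu=Eu$. The two sequences $u$ obtained in this way are independent, because $W$ is invertible.
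\end{proof}

\subsection{Continuation to the imaginary axis}

\begin{lemma}\label{lemdisc}
Let $\la\in\RR$ and $C>0$. Suppose that, for all $\al$ in a non-empty open subset $\Omega$ of the upper half-plane, $L_\nu(\al,\la)$ has a multiple eigenvalue of modulus at most~$C$. Then $\la\in\cD$.
\end{lemma}

\begin{proof}
Choose $\eps>0$ such that $\Omega$ meets the half-plane $\IM\al>\eps$. Put $\rho=e^{2\pi\IM\al}$, so that $\big||D_m|-\rho^{|m|}\big|\le1$. Take $n\in\NN+\nu$ so large that
\[
\rho^{n+1/2}-\rho^n>1+C+|\la|\,\|V\|\qquad\text{whenever }\IM\al>\eps .
\]
The circle $|E|=\rho^{n+1/2}$ is then at distance greater than $|\la|\,\|V\|$ from every~$D_m$. On this circle, the resolvent
\[
(D-E)^{-1}\big(I+t\la V(D-E)^{-1}\big)^{-1}
\]
of $D+t\la V$ exists for $0\le t\le1$, and it is locally holomorphic in~$\al$. The rank of the Riesz projection does not depend on~$t$, so it equals $2n+1$.

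The power sums of the $2n+1$ eigenvalues of $L_\nu(\al,\la)$ inside the circle are traces of contour integrals of the resolvent. They are thus holomorphic for $\IM\al>\eps$, and so is the discriminant of these eigenvalues. The discriminant vanishes on an open set, hence identically. For $\al=i\tau$ with $\tau>\eps$, the eigenvalues inside the circle are $E_0,\dots,E_{2n}$. Therefore $\la\in\cD$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propcont}]
By compactness, the sets $\cY_{M,\nu}$ are covered by countably many neighbourhoods as in Lemma~\ref{lemlocal}(i). It is enough to consider one of them.

The set $\cK$ is the closure of a Jordan domain with rectifiable boundary, and $\cK\cap\RR$ is part of this boundary. We use the Riesz--Privalov theorem: a function continuous on the closure of such a domain and holomorphic inside vanishes identically if it vanishes on a boundary set of positive length \cite[Ch.~10]{Du}.

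Let $\la\notin\cD$ be real with $|\la-\la_0|<\delta$. By Lemmas~\ref{lemlocal}(ii) and~\ref{lemdisc}, $G(\cdot,\la)$ is not identically zero. Hence its real zeros form a null set. With Lemma~\ref{lemlocal}(i), this proves the first assertion.

For the second, fix one such coupling~$\la_1$. For real $\al\in\cK$ outside a null set we have $G(\al,\la_1)\neq0$. The holomorphic function $G(\al,\cdot)$ then has only countably many zeros.
\end{proof}

\section{Two properties of Toeplitz matrices}\label{sectoep}

We now use the variable $z=e^{2\pi i\theta}$. Integrals are taken over the unit circle with respect to $d\theta$, and $(f)_j$ is the $j$th Fourier coefficient of~$f$. For a real function $W$, let
\[
T_N(W)=\big((W)_{i-j}\big)_{0\le i,j<N}.
\]
It acts on the coefficients of polynomials of degree less than~$N$.

\subsection{The corner of the resolvent}

Let $g_n(E)$ be the entry of index $(n,0)$ of $(T_{n+1}(V)-E)^{-1}$. It is a rational function of~$E$. The next lemma is the only place in the proof of Proposition~\ref{propcount} where the assumption on the smallest period is used.

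\begin{lemma}\label{lemcorner}
For all large $n$, the function $g_n$ is not identically zero.
\end{lemma}

The asymptotic formula in the proof is of a kind familiar for Verblunsky coefficients of analytic weights \cite[Ch.~7]{Si}.

\begin{proof}
We regard $V$ as a holomorphic function of $z$ in an annulus around the unit circle.

\emph{Choice of the energies.} Let $E$ be slightly smaller than $\min V$. By the open mapping theorem, $V-E$ has zeros near the unit circle, and it has none on it. These zeros are symmetric under $z\mapsto1/\bar z$, so some of them lie outside the circle.

We can thus find $R>1$ and a compact interval $I\subset(-\infty,\min V)$ with the following properties. The function $V$ is holomorphic near $1\le|z|\le R$. For $E\in I$, the zeros of $V-E$ in this annulus exist, are simple, and avoid its boundary. They are then real analytic functions $z_i(E)$, and so are their moduli. After shrinking $I$ and renumbering, we have on~$I$
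\[
|z_1|=\dots=|z_\ell|=r(E),\qquad |z_i|>r(E)\quad\text{for }i>\ell .
\]
Write $z_i=re^{i\varphi_i}$ for $i\le\ell$, with $\varphi_i$ real analytic.

For $i\neq j$, the difference $\varphi_i-\varphi_j$ is not constant. Otherwise $z_j=\zeta z_i$ with a constant $\zeta\neq1$ of modulus~$1$. Then $V(\zeta z)=V(z)$ along the arc $z_i(I)$, hence identically, contrary to the assumption on the period.

\emph{An asymptotic formula.} For $E\in I$, the weight $W=V-E$ is positive. Write $W=hh^*$, where $h$ is holomorphic and zero-free near the closed unit disc, $h(0)>0$, and $h^*(z)=\overline{h(1/\bar z)}$. These functions depend continuously on~$E$. Put
\[
f=\frac1{h(0)h},\qquad \mean{u,v}_W=\int u\bar vW .
\]
The function $Wf=h^*/h(0)$ has mean~$1$ and no positive frequency.

Let $p$ be the orthogonal projection of $f$, for $\mean{\cdot,\cdot}_W$, on the polynomials of degree at most~$n$. Then $(Wp)_j=(Wf)_j=\delta_{j0}$ for $0\le j\le n$. Thus $p$ is the first column of $T_{n+1}(W)^{-1}$, and $g_n(E)=(p)_n$.

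For a function $u$ on the circle, write $u^\#=z^n\bar u$. The polynomial $p^\#$ satisfies $(Wp^\#)_j=\delta_{jn}$ for $0\le j\le n$, so $(p)_n=\mean{p,p^\#}_W$. Moreover
\[
\mean{p,f^\#-p^\#}_W=\mean{f-p,p^\#}_W=0 .
\]
It follows that
\[
\big|g_n(E)-\mean{f,f^\#}_W\big|=\big|\mean{f-p,f^\#-p^\#}_W\big|\le\|f-p\|_W^2 .
\]
Since $1/h=h^*/W$, the function $f$ is holomorphic for $|z|<r$. Comparing $p$ with the Taylor polynomial of $f$ gives $\|f-p\|_W=O(r^{-3n/4})$. On the other hand, by the residue theorem,
\[
h(0)^2\mean{f,f^\#}_W=\int z^{-n}\frac{(h^*)^2}{W}
=-\sum_i z_i^{-n-1}\frac{h^*(z_i)^2}{V'(z_i)}+O(R^{-n}).
\]
Therefore, uniformly on $I$,
\[
r(E)^ng_n(E)=\sum_{i\le\ell}c_i(E)e^{-in\varphi_i(E)}+o(1),
\]
where the $c_i$ are continuous and do not vanish.

\emph{Conclusion.} The differences $\varphi_i-\varphi_j$ are analytic and non-constant. By the Riemann--Lebesgue lemma,
\[
\int_I|r^ng_n|^2\,dE\longrightarrow\sum_{i\le\ell}\int_I|c_i|^2\,dE>0. \qedhere
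\]
\end{proof}

\subsection{Kernel vectors vanishing at both ends}

The following lemma belongs to the classical theory of singular Toeplitz matrices \cite{HR}. We give a direct proof.

\begin{lemma}\label{lemkernel}
Let $W\not\equiv0$ be real analytic on the circle, and let $N_0\ge3$. It is impossible that, for every $N\in N_0+2\NN$, the kernel of $T_N(W)$ contains a non-zero vector whose first and last coordinates vanish.
\end{lemma}

\begin{proof}
Consider such a vector. Write it as $z^ip$, where $p$ is a polynomial of degree $a$ with $p(0)\neq0$. Then $i\ge1$, $i+a\le N-2$, and $(Wp)_j=0$ for $-i\le j\le N-1-i$.

Let $[-r^-,a+r]$ be the maximal interval of integers which contains $[0,a]$ and on which $(Wp)_j=0$. We have
\[
(W|p|^2)_j=\sum_{l=0}^a(Wp)_{j+l}\,\overline{(p)_l}.
\]
Thus $[-r^-,r]$ is the maximal interval around $0$ on which the coefficients of $W|p|^2$ vanish. This function is real and not identically zero, so $r^-=r<\infty$. From $r\ge i$ and $a+r\ge N-1-i$ we get
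\begin{equation}\label{eqar}
a\le N-3,\qquad a+2r\ge N-1 .
\end{equation}

Let $p',a',r'$ be the corresponding data for $N+2$, and put $j=a+r+1-a'$. By \eqref{eqar}, $a'\le N-1\le a+2r$, so $j\ge-r$. We compute $\int Wp\,\overline{z^jp'}$ in two ways:
\[
\sum_{l=0}^{a'}(Wp)_{j+l}\,\overline{(p')_l}=\sum_{l=0}^a(p)_l\,\overline{(Wp')_{l-j}} .
\]
On the left only the term $l=a'$ survives, and it is not zero. On the right the indices $l-j$ range over $[-j,a'-r-1]$. They cannot all lie in $[-r',a'+r']$, so $j>r'$. This means that $a'+r'\le a+r$.

Hence $a+r$ stays bounded as $N$ increases, which contradicts~\eqref{eqar}.
\end{proof}

\section{The strong coupling limit}\label{secstrong}

This section contains the proof of Proposition~\ref{propcount}. We follow a double eigenvalue while $\tau$ and $\la$ both tend to infinity. The use of analytic eigenvalue branches in a singular limit to prove simplicity is in the spirit of~\cite{HJ}.

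Suppose that $\cD$ is uncountable. Then there are $\nu$, $J$, $\ell$, $\tau_0$ and an uncountable set $\cD'\subset[-\ell,\ell]$ such that, for $\la\in\cD'$ and $\tau\ge\tau_0$, the eigenvalues $E_0,\dots,E_J$ of $L_\nu(i\tau,\la)$ are not all distinct. Recall that $D_m=2\cosh(2\pi\tau m)$, so that $D_{m+1}/D_m\to\infty$ as $\tau\to\infty$, for each $m\ge0$.

\subsection{A double branch}

Fix $\tau$. By Rellich's theorem \cite[Theorem~VII.3.9]{Ka}, the eigenvalues of $D+\la V$ are given by real analytic functions of $\la\in\RR$, with analytic orthonormal eigenvectors. Their derivatives are bounded by~$\|V\|$. For each $m>0$, exactly two branches take the value $D_m$ at $\la=0$.

For large $\tau$, the intervals $[D_m-\ell\|V\|,D_m+\ell\|V\|]$, $m\ge0$, are disjoint. So for each $\la\in\cD'$ there is $m$ with $0<m\le J+1$ such that the two branches issued from $D_m$ meet at~$\la$. One value of $m$ serves for uncountably many $\la$, and these two branches then coincide on~$\RR$. Call the common branch $F_\tau$. From now on $\tau$ tends to infinity along a sequence on which $m$ is constant.

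For $s>0$, the number $e_\tau(s)=sF_\tau(1/s)$ is an eigenvalue of $sD+V$ of multiplicity at least~$2$. If $u$ is the analytic unit eigenvector of the branch, then $e_\tau'=\mean{Du,u}$. Hence
\begin{equation}\label{eqe}
|e_\tau(s)-sD_m|\le\|V\|,\qquad 0\le se_\tau'(s)\le|e_\tau(s)|+\|V\|.
\end{equation}

\subsection{Passing to Toeplitz matrices}

Let $n\in\NN+\nu$ with $n>m$. The compression of $V$ to the sequences supported in $[-n,n]$ is $T^{(n)}=T_{2n+1}(V)$. Let $\Pi$ be the orthogonal projection on the two coordinates~$\pm n$.

\begin{lemma}\label{lemlimit}
Suppose that $s=s(\tau)$ satisfies $sD_n\to\sigma\in[0,\infty)$, $sD_{n+1}\to\infty$ and $e_\tau(s)\to e\in\RR$. Then $e$ is an eigenvalue of $T^{(n)}+\sigma\Pi$ of multiplicity at least~$2$.
\end{lemma}

\begin{proof}
Take two orthonormal eigenvectors of $sD+V$ for $e_\tau(s)$. For each of them, $\mean{sDu,u}=e_\tau(s)-\mean{Vu,u}$ is bounded. Hence
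\[
\sum_{|j|>n}|u_j|^2=O\big((sD_{n+1})^{-1}\big)\to0 .
\]
Along a subsequence they converge to orthonormal vectors supported in $[-n,n]$. Since $sD_j\to0$ for $|j|<n$, the eigenvalue equations of index $|j|\le n$ become $(T^{(n)}+\sigma\Pi)u=eu$ in the limit.
\end{proof}

\subsection{End of the proof of Proposition~\ref{propcount}}

By \eqref{eqe}, for each $n>m$, the non-decreasing functions $\sigma\mapsto e_\tau(\sigma/D_n)$ are bounded and equicontinuous on compact subsets of $(0,\infty)$ as $\tau\to\infty$. After a diagonal extraction they converge, for every $n>m$, to continuous functions~$f_n$. By Lemma~\ref{lemlimit}, $f_n(\sigma)$ is a multiple eigenvalue of $T^{(n)}+\sigma\Pi$.

\emph{Step 1: $f_n$ is constant for all large $n$.} Otherwise $f_n$ takes infinitely many values $E=f_n(\sigma)$ outside the spectrum of~$T^{(n)}$. The corresponding eigenvectors satisfy
\[
u=-\sigma(T^{(n)}-E)^{-1}\Pi u .
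\]
So $\Pi$ is injective on the eigenspace, and maps it onto the two-dimensional range of~$\Pi$. Consequently
\[
\Pi(T^{(n)}-E)^{-1}\Pi=-\sigma^{-1}\Pi ,
\]
and in particular $g_{2n}(E)=0$. The rational function $g_{2n}$ therefore vanishes identically. For large $n$ this is excluded by Lemma~\ref{lemcorner}.

\emph{Step 2: the constant value $c_n$ of $f_n$ does not depend on $n$, for large~$n$.} Since $e_\tau$ is non-decreasing, $c_{n+1}\le c_n$. Suppose that the inequality is strict. Choose $c\in(c_{n+1},c_n)$ outside the spectrum of $T^{(n)}$. For large $\tau$ there is $s(\tau)$ with $e_\tau(s(\tau))=c$.

For every $\sigma>0$ we have $e_\tau(\sigma/D_n)\to c_n>c$, so $s(\tau)D_n\to0$. In the same way $s(\tau)D_{n+1}\to\infty$. By Lemma~\ref{lemlimit}, $c$ is an eigenvalue of $T^{(n)}$, a contradiction.

\emph{Step 3.} Call $c$ the common value of the~$c_n$. For large $n$, it is an eigenvalue of $T^{(n)}+\sigma\Pi$ for all $\sigma>0$. One of the finitely many analytic eigenvalue branches of this family is thus constant and equal to~$c$. Its derivative is $\|\Pi u\|^2$, where $u$ is its unit eigenvector. Hence $\Pi u=0$ and $T^{(n)}u=cu$.

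This holds for all large $n\in\NN+\nu$, which contradicts Lemma~\ref{lemkernel} for $W=V-c$. \qed

\section{Potentials without exceptional couplings}\label{secexpl}

This section contains the proof of Proposition~\ref{propexpl}. We fix $\la\ne0$, put $U=\la V$, and suppose that $\la\in\cD$, with some value of~$\nu$.

\subsection{Non-vanishing Fourier coefficients}

Along a sequence $\tau\to\infty$, the operator $D+U$ has a double eigenvalue $E$ with $|E-D_m|\le\|U\|$, for a fixed $m>0$. Its unit eigenvectors satisfy $\|(D-D_m)u\|\le2\|U\|$, so they concentrate on the coordinates~$\pm m$. In the limit, the matrix
\[
\la\begin{pmatrix}V_0&V_{2m}\\V_{-2m}&V_0\end{pmatrix}
\]
has a double eigenvalue. Hence $V_{2m}=0$, which settles the first case.

\subsection{A single minimum}

Assume now that $U$ has a single minimum point and $\osc U\le4$. We write $E_j(\tau)$ for the eigenvalues of $L_\nu(i\tau,\la)$.

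\begin{lemma}\label{lemmult}
For every $\tau>0$, each eigenvalue has multiplicity at most~$2$.
\end{lemma}

\begin{lemma}\label{lemsemi}
For each $j$, one has $E_j(\tau)<E_{j+1}(\tau)$ for all small $\tau>0$.
\end{lemma}

\begin{proof}[Lemmas~\ref{lemmult} and~\ref{lemsemi} imply the second case of Proposition~\ref{propexpl}]
The resolvent depends analytically on~$\tau$, so the sets $\{\tau>0\mid E_j(\tau)=E_{j+1}(\tau)\}$ are closed. Finitely many of them cover a half-line. One of them, say $\Sigma$, therefore has interior points.

At any point of $\Sigma$, the pair $E_j,E_{j+1}$ is isolated from the other eigenvalues, by Lemma~\ref{lemmult}. Hence $(E_{j+1}-E_j)^2$ is real analytic near that point. The interior of $\Sigma$ is thus closed in $(0,\infty)$, and $\Sigma=(0,\infty)$. This contradicts Lemma~\ref{lemsemi}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemmult}]
We use a zero-counting argument of P\'olya's type. Let $f\not\equiv0$ be holomorphic near the strip $|\IM\theta|\le\tau/2$, real on $\RR$, with $f(\theta+1)=\pm f(\theta)$. Denote by $\zeta(f)$ the number of its real zeros per period, counted with multiplicity, and put
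\[
\cM f(\theta)=f(\theta+i\tau/2)+f(\theta-i\tau/2).
\]
The Fourier multiplier of $\cM$ is positive, so $\cM f\not\equiv0$.

Let $n_0$ be the number of zeros of $f$ per period in the open strip, and $n_1$ the number on its upper edge. For real $\theta$, write $f(\theta+i\tau/2)=a(\theta)e^{i\varphi(\theta)}$ with $a$ and $\varphi$ real analytic. By the argument principle and the symmetry of~$f$,
\[
\varphi(\theta+1)-\varphi(\theta)=-\pi(n_0+n_1).
\]
So $\cos\varphi$ has at least $n_0+n_1$ distinct zeros per period. Since $\cM f=2a\cos\varphi$ on~$\RR$, we get
\[
\zeta(\cM f)\ge n_0+2n_1\ge\zeta(f).
\]
If $\zeta(\cM f)=\zeta(f)$, then $\cM f$ has at least $n_0=\zeta(\cM f)$ distinct real zeros per period, so all of them are simple.

Now let $\psi$ be a real eigenfunction, with eigenvalue~$E$. Being in the domain of $D$, it is holomorphic for $|\IM\theta|<\tau$. Then $D\psi=(E-U)\psi$ is analytic near~$\RR$, so $\psi$ is holomorphic near $|\IM\theta|\le\tau$. We have
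\[
\cM^2\psi=(E+2-U)\psi .
\]
Since $D\ge2$ and $U$ is not constant, $E>2+\min U$. As $\osc U\le4$, this gives $E+2-U>0$. Therefore
\[
\zeta(\psi)=\zeta(\cM^2\psi)\ge\zeta(\cM\psi)\ge\zeta(\psi).
\]
Equality holds throughout, so the real zeros of $\cM^2\psi$, which are those of~$\psi$, are simple.

The map $\psi\mapsto(\psi(0),\psi'(0))$ is thus injective on the real eigenfunctions for~$E$. These span the eigenspace, because it is invariant under complex conjugation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemsemi}]
After a translation, $U(\theta)=\min U+c\theta^{2d}+O(\theta^{2d+1})$ with $c>0$ and $d\ge1$. Let $\mu_0<\mu_1<\cdots$ be the eigenvalues of $-\partial_x^2+cx^{2d}$ on $L^2(\RR)$; they are simple. Put $\eps=\tau^{1/(d+1)}$. It suffices to show that
\[
\eps^{-2d}\big(E_j(\tau)-2-\min U\big)\longrightarrow\mu_j\qquad\text{as }\tau\to0 .
\]

For the lower bound, note that $D_m-2=4\sinh^2(\pi\tau m)\ge(2\pi\tau m)^2$. Hence $D-2+U\ge-\tau^2\partial_\theta^2+U$. For the latter operator, whose potential has a single minimum point, the analogous limit is classical. It follows from the scaling $\theta=\eps x$ and Dirichlet--Neumann bracketing.

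For the upper bound, let $f$ be a function on $\RR$ whose Fourier transform is smooth and compactly supported. Put
\[
f_\eps(\theta)=\eps^{-1/2}\sum_{l\in\ZZ}e^{-2\pi i\nu l}f\big((\theta+l)/\eps\big).
\]
Its frequencies $m\in\ZZ+\nu$ satisfy $\tau|m|=O(\eps^d)$, so $D_m-2=(2\pi\tau m)^2(1+o(1))$ on them. Since $f$ decays rapidly, $\|f_\eps\|\to\|f\|$ and
\[
\eps^{-2d}\big\langle(D-2+U-\min U)f_\eps,f_\eps\big\rangle\longrightarrow\int_\RR\big(|f'|^2+cx^{2d}|f|^2\big)\,dx .
\]
Such functions $f$ are dense in the form domain of $-\partial_x^2+cx^{2d}$, and the min-max principle gives the upper bound.
\end{proof}

\end{document}
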